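\documentclass[10pt]{article}
\usepackage{mathptmx}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\proof{\noindent{\bf Proof. }}
\def\fin{\hfill$\square$\medskip}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\tW}{\widetilde{W}}

\begin{document}
\title{Propagation of Wigner measures for general excitations\\ of the infinitely extended dilute Bose gas}
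\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas at positive density, with a repulsive interaction of finite range which may be a hard core. The gas parameter tends to zero and there is no upper bound on the size of the box. We consider all the states whose total energy exceeds the ground state energy by at most the energy of a bounded number of healing volumes. Their Wigner measures are carried by the Ginzburg--Landau energy space, and they are transported by the Gross--Pitaevskii flow with non-vanishing condition at infinity. The excitation energy $\Gamma$-converges to the Ginzburg--Landau energy. No error term grows with the volume, so that a single vortex ring or sound pulse is resolved in the thermodynamic limit.
\end{abstract}

\section{Introduction}
We start with the model and the two main theorems. The objects involved are discussed further in Section~\ref{se.local}.

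Let $V:\rz^3\to[0,+\infty]$ be measurable and even, and suppose that for some $R_0>0$ and $c_0\in(0,1]$
$$
V(x)=0\quad\text{for }|x|>R_0\,,\qquad V(x)\geq c_0\quad\text{for }|x|<c_0\,.
$$
Hard spheres are allowed. The unit of length is chosen so that the scattering length $\mathfrak a$ satisfies
\begin{equation}\label{eq.scat}
8\pi\mathfrak a:=\min_{\omega\in\dot H^1(\rz^3)}\int_{\rz^3}2|\nabla\omega|^2+V(1-\omega)^2=1\,.
\end{equation}
On the bosonic Fock space over $L^2(\Lambda)$, $\Lambda=\rz^3/L\zz^3$, we use the relations $[a_x,a_y^*]=\eps\delta(x-y)$ and the operators
$$
H_\eps=\int\nabla a_x^*\cdot\nabla a_x\,dx+\frac1{2\eps}\iint V_\eps(x-y)\,a_x^*a_y^*a_ya_x\,dxdy\,,\qquad
\N=\int a_x^*a_x\,dx\,,
$$
with $V_\eps=\eps^{-2}V(\cdot/\eps)$. On $n$ particles, $H_\eps=\eps\big(-\sum_j\Delta_j+\sum_{j<k}V_\eps(x_j-x_k)\big)$ and $\N=\eps n$. The \emph{excitation energy} and the evolution of a normal state are
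$$
K_\eps=H_\eps-\N-\inf\mathrm{spec}\,(H_\eps-\N)\geq0\,,\qquad
\varrho_\eps(t)=e^{-i\frac t\eps K_\eps}\varrho_\eps e^{i\frac t\eps K_\eps}\,.
$$
After multiplying all lengths by $1/\eps$, this is a gas with the \emph{fixed} potential $V$ and the chemical potential $\eps^2$, in a box of side $L/\eps$. Its density is close to $\eps^2$ and its healing length is $1/\eps$. Thus $\eps\to0$ is the dilute limit, and $L\to\infty$ at fixed $\eps$ is the thermodynamic limit. Throughout the paper $\eps$ runs along a sequence tending to $0$, and $L=L_\eps\to\infty$ \emph{at an arbitrary rate}.

A test function $\xi\in C_c^\infty(\rz^3)$ is a function on $\Lambda$ when $L$ is large, and we set $W(\xi)=e^{i(a(\xi)+a^*(\xi))}$. A Borel probability measure $\mu$ on $L^2_{loc}(\rz^3)$ is the Wigner measure of $(\varrho_\eps)$ if
$$
\forall\xi\in C_c^\infty(\rz^3)\,,\qquad\lim_{\eps\to0}\Tr[\varrho_\eps W(\xi)]=\int w_\xi(u)\,d\mu(u)\,,\qquad w_\xi(u):=e^{2i\re\la\xi,u\ra}\,.
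$$
The one-particle density matrix $\gamma_\eps(t)$ has the kernel $\Tr[\varrho_\eps(t)a_y^*a_x]$.

The classical objects are the Ginzburg--Landau energy, its domain,
$$
\cG(u)=\int_{\rz^3}|\nabla u|^2+\frac12(|u|^2-1)^2\,,\qquad\cE=\{u\in H^1_{loc}(\rz^3):\ \cG(u)<\infty\}\,,
$$
and the equation proposed by Gross \cite{Gro} and Pitaevskii \cite{Pit} for a superfluid,
\begin{equation}\label{eq.GP}
i\partial_tu=\cN(u):=-\Delta u+(|u|^2-1)u\,.
\end{equation}
G\'erard \cite{Ger} proved that \eqref{eq.GP} defines a global continuous flow $\mathbf F_t$ on $\cE$ which conserves $\cG$. The elements of $\cE$ have infinite mass. They describe localized disturbances of an infinite fluid at rest.

\medskip
Wigner measures in infinite dimension were introduced by Ammari and Nier \cite{AN1}. For bounded interactions, these authors showed in \cite{AN2} that the mean field flow transports the Wigner measures of general states, provided that all the moments of $\N$ converge to those of the measure. Singular mean field interactions were then treated through the Liouville equation \cite{AN3,AL,Rou}. In all these works the total mass $\Tr[\varrho_\eps\N]$ is bounded. The same is true of the derivations of the Gross--Pitaevskii equation by Erd\H os, Schlein and Yau \cite{ESY1,ESY2} (see also \cite{CHPS}), Pickl \cite{Pic}, Benedikter, de Oliveira and Schlein \cite{BdOS}, and Brennecke and Schlein \cite{BS}. There the whole cloud has the size of one healing length, and $V$ is integrable.

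Localized excitations of a large gas were studied by Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP}, for condensed states with a smooth mean field interaction. In our notation they need $L^9\ll\eps^{-1}$. Petrat, Pickl and Soffer \cite{PPS} reach $L^3\leq\eps^{-1+\delta}$, and they point out the difficulty of letting the volume diverge at fixed density. The number of particles outside the condensate is then much larger than the number of particles in the excitation. Ferretti \cite{Fer} takes the thermodynamic limit first, for weakly interacting bosons in coherent-type states, and obtains the convergence of the one-particle density matrix to the projection on the order parameter.

An estimate per unit volume, however accurate, cannot detect a single vortex ring in an infinite gas. The next two theorems do.

\begin{thm}\label{th.main}
Let $(\varrho_\eps)$ be normal states with Wigner measure $\mu_0$, such that
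\begin{equation}\label{eq.hyp}
\sup_\eps\Tr[\varrho_\eps K_\eps]<+\infty\,.
\end{equation}
Then $\mu_0(\cE)=1$, and for every $t\in\rz$ the states $(\varrho_\eps(t))$ have the Wigner measure
$$
\mu_t=(\mathbf F_t)_*\mu_0\,.
$$
Moreover, for every real $\phi\in C_c^\infty(\rz^3)$,
$$
\lim_{\eps\to0}\phi\,\gamma_\eps(t)\,\phi=\int|\phi u\ra\la\phi u|\,d\mu_t(u)\qquad\text{in trace norm.}
$$
Both limits are unchanged when $t$ is replaced by $t_\eps\to t$ on the quantum side.
\end{thm}

\begin{thm}\label{th.energy}
{\bf i)} Every sequence of normal states satisfying \eqref{eq.hyp} has a subsequence with a Wigner measure $\mu$. Along any such subsequence,
$$
\int\cG(u)\,d\mu(u)\leq\liminf_{\eps\to0}\Tr[\varrho_\eps K_\eps]\,.
$$
{\bf ii)} Every probability measure $\mu$ on $\cE$ with $\int\cG\,d\mu<\infty$ is the Wigner measure of a sequence of normal states such that $\Tr[\varrho_\eps K_\eps]\to\int\cG\,d\mu$.
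\end{thm}

\noindent\textbf{Comments:}
The bound \eqref{eq.hyp} is the only real assumption, since the Wigner measure exists after an extraction. The states need not be condensed, their energy need not converge to $\int\cG\,d\mu_0$, and the classical solutions have no regularity beyond the energy space. By Theorem~\ref{th.energy}, every finite energy solution of \eqref{eq.GP} occurs.

Since $L_\eps$ is arbitrary, the thermodynamic limit may be taken before the dilute limit. Corollary~\ref{co.unif} gives a formulation which is uniform in $L$.

The ground state energy subtracted in $K_\eps$ is of order $L^3$, and its asymptotic expansions \cite{Dys,LY,BBCOS} have errors proportional to $L^3$. Theorem~\ref{th.energy} identifies energy differences up to a \emph{total} error $o(1)$. Its proof uses no information on the value of the ground state energy. It does not use Bose--Einstein condensation at long distances either, for which we refer to the recent preprint \cite{OAI}.

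The results concern zero temperature and bounded times in healing units. They come with no rate of convergence.

The proof exploits the positivity of $K_\eps$ three times. First, removing particles near a point cannot make $K_\eps$ negative. This bounds the local energy by $K_\eps$, uniformly in $L$, for all states and hence for all times. Second, neither can a local translation of the field. We implement such translations with Weyl operators dressed by a Jastrow factor, which is necessary for hard cores. Third, neither can a magnetic field, by the diamagnetic inequality. The last two facts make the limiting field an almost minimizer of $\cG$, in a sense strong enough to force $\cG(u)<\infty$. The same dressed operators give the Liouville equation, which we solve by a superposition principle as in \cite{AN3,AL}. The sources of the other tools are indicated where they are used.

\bigskip
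\noindent\textbf{Outline:}
Section~\ref{se.local} contains the local a priori bounds and the construction of Wigner measures. The dressed fields are studied in Section~\ref{se.dress}. Theorem~\ref{th.energy} is proved in Section~\ref{se.energy} and Theorem~\ref{th.main} in Section~\ref{se.dyn}. Section~\ref{se.ex} applies them to ground states, obstacles and vortex rings.

\section{Local information carried by the excitation energy}\label{se.local}
We show that $K_\eps$ controls the energy and the number of close pairs in every ball, and we deduce the basic properties of Wigner measures.

\subsection{Fock space}
Let $X=\{x_1,\dots,x_n\}$ denote a finite configuration in $\Lambda$, and put $X^j=X\setminus x_j$. After multiplying each sector by a constant, the Fock space is $L^2(dX)$, where
$$
\int dX=\sum_{n\geq0}\frac1{\eps^nn!}\int_{\Lambda^n}d x_1\cdots dx_n\,,\qquad
\int dx\int dX\,G(x,X)=\eps\int dX\sum_jG(x_j,X^j)\,.
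$$
In this representation
$$
(a_x\Psi)(X)=\Psi(X\cup x)=:\psi(x,X)\,,\quad a(\xi)=\int\bar\xi(x)a_x\,dx\,,\quad (a^*(\xi)\Psi)(X)=\eps\sum_j\xi(x_j)\Psi(X^j)\,.
$$
The local number operator is $\N_B=\eps\,\#(X\cap B)$. For $\xi$ supported in $B$ we have $\|a^\sharp(\xi)\Psi\|\leq\|\xi\|_2\|(\N_B+\eps)^{1/2}\Psi\|$, where $a^\sharp$ is $a$ or $a^*$. The closed quadratic form of $H_\eps$ is
$$
H(\Psi)=\int_\Lambda e_\Psi(x)\,dx\,,\qquad e_\Psi(x)=\int dX\,\Big(|\nabla_x\psi|^2+\frac12\sum_jV_\eps(x-x_j)|\psi|^2\Big)\,,
$$
with $0\cdot\infty=0$. Its domain is denoted by $\cQ$. The dynamics takes place in the closure $\cH$ of $\cQ$, which is a proper subspace of the Fock space when there is a hard core. We write $K(\Phi,\Psi)$ for the form of $K_\eps$, and
$$
K(\Psi)=K(\Psi,\Psi)\,,\qquad\|\Psi\|_K^2=\|\Psi\|^2+K(\Psi)\,.
$$
Scalar products are antilinear on the left. A sequence $\Psi=(\Psi_\eps)$ is called \emph{admissible} when $\|\Psi_\eps\|_K$ is bounded. We usually omit the index $\eps$.

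A normal state $\sum_i|\Psi_i\ra\la\Psi_i|$ is treated as the vector $(\Psi_i)_i\in\cH\otimes\ell^2$. All our inequalities are between quadratic or sesquilinear forms and can be summed over $i$, so the proofs are written for vectors.

Constants do not depend on $\eps$ or $L$. They may depend on $V$, on the test functions and on the radii of the balls involved, but not on their centres. For a ball $B$, the concentric ball with radius increased by $1$ is $B'$. We always take $\eps$ small and $L$ large.

\subsection{Local energy bounds}
Let $\lambda_n(s)$ be the bottom of the Neumann spectrum of $-\sum_j\Delta_j+\sum_{j<k}V_\eps(x_j-x_k)$ for $n$ particles in a cube $Q$ of side $s$, with no symmetry condition. We need a rough version of the bound of Lieb and Yngvason \cite{LY} which holds at all densities. The proof uses their cell method.

\begin{lem}\label{le.cube}
For all $n$ and all $s\geq\eps$, $\ \lambda_n(s)\geq c\,\eps s^{-3}n(n-1)$.
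\end{lem}
\proof
\textbf{1)} Suppose that $2\leq n\leq\delta s/\eps$, with $\delta\leq1$ small. Let $\Phi$ be normalized, with energy $\lambda$. Freeze $x_2,\dots,x_n$, and let $\varphi$ be the resulting function of $x_1$, with mean value $m$ on $Q$. Set
$$
q=\int_Q|\nabla\varphi|^2+\frac12\sum_{j\geq2}V_\eps(\cdot-x_j)|\varphi|^2\,,\quad
\sigma=\eps^{-3}\sum_{j\geq2}1_{Q\cap B(x_j,c_0\eps)}\,,\quad
A=\frac\eps{n-1}\sum_{\substack{j,k\geq2\\ j\neq k}}\frac1{|x_j-x_k|}\,.
$$
Then $\int\sigma$ is comparable to $n-1$, and $\eps\int\sigma|\varphi|^2\leq Cq$. Since $|\varphi(x)-m|\leq C\int_Q|x-y|^{-2}|\nabla\varphi(y)|\,dy$,
$$
|m|\int\sigma\leq\int\sigma|\varphi|+C\|\nabla\varphi\|_2\Big(\iint\frac{\sigma(x)\sigma(y)}{|x-y|}\Big)^{1/2}\leq C\Big(\frac{n-1}\eps(1+A)\,q\Big)^{1/2}.
$$
The Poincar\'e inequality gives $s^{-3}\int|\varphi|^2\leq|m|^2+Cq/s$. Using $(1+A)^{-1}\geq1-A$ we obtain
$$
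\eps(n-1)s^{-3}(1-A)\int_Q|\varphi|^2\leq Cq\,.
$$
We integrate over the frozen variables and sum over the choice of the free one. With the Hardy-type inequality $\int_Q|x-y|^{-1}|\varphi|^2\leq C\int_Q(s|\nabla\varphi|^2+s^{-1}|\varphi|^2)$, this yields
$$
\eps s^{-3}n(n-1)\leq C\lambda+C\eps^2s^{-3}n(n-1)\big(s\lambda+n/s\big)\leq C\lambda+C\delta\,\eps s^{-3}n(n-1)\,.
$$
The claim follows in this case, for a fixed small $\delta$.

\textbf{2)} Since $V\geq0$, we have $\lambda_n\geq\lfloor n/p\rfloor\lambda_p$. Put $s_0=\max(4,2/\delta)$. With $p=\lfloor\delta s/\eps\rfloor$, Step 1 gives for all $n$
\begin{equation}\label{eq.cube2}
\lambda_n(s)\geq c\,\eps s^{-3}n\min(n-1,s/\eps)\qquad\text{when }s\geq s_0\eps\,.
\end{equation}

\textbf{3)} For $\eps\leq s\leq2s_0\eps$, scaling and the Poincar\'e inequality give $\lambda_2(s)\geq c\eps^{-2}$. Moreover at least $cn^2-n$ pairs are at distance less than $c_0\eps$. Hence $\lambda_n(s)\geq c\eps^{-2}\max(\lfloor n/2\rfloor,cn^2-n)$, which proves the lemma for these values of $s$.

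\textbf{4)} There remains the case $s\geq s_0\eps$, $n\eps>s$. Split $Q$ into $p^3$ Neumann cubes of side $s'=s/p$, with $p=\min(\lfloor\sqrt{n\eps/s}\rfloor,\lfloor s/(s_0\eps)\rfloor)$. The mean occupation number is $\bar n=n/p^3\geq s'/\eps\geq s_0$. At least half of the particles lie in cubes whose occupation number $n'$ is at least $\bar n/2$, so that $n'-1\geq\bar n/4$. Either $\bar n\leq4s'/\eps$ and we use \eqref{eq.cube2}, or $s'\leq2s_0\eps$ and we use Step 3. In both cases $\lambda_n(s)\geq c\eps s'^{-3}n\bar n=c\eps s^{-3}n^2$.
\fin

By conditioning on the particles outside a cube $Q\subset\Lambda$ of side $s\geq\eps$, we get
\begin{equation}\label{eq.super}
\la\Psi,\N_Q(\N_Q-\eps)\Psi\ra\leq Cs^3\int_Qe_\Psi\,.
\end{equation}
In particular $H_\eps-\N$ is bounded from below and has a compact resolvent. The next proposition plays the part of Ruelle's superstability estimates \cite{Rue}.

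\begin{prop}\label{pr.local}
For every ball $B$, all $\Psi\in\cQ$, $\eps\leq s\leq1$ and $\alpha\in\{0,1,2\}$,
\begin{gather}
\int_Be_\Psi+\|\N_B\Psi\|^2\leq C\|\Psi\|_K^2\,,\label{eq.loc1}\\
\eps^2\int dX\sum_{j\neq k}1_B(x_j)\frac{1_{\{|x_j-x_k|\leq s\}}}{(|x_j-x_k|+\eps)^\alpha}\,|\Psi(X)|^2\leq Cs^{3-\alpha}\|\Psi\|_K^2\,.\label{eq.loc2}
\end{gather}
\end{prop}
\proof
Let $\theta(x)=\frac12e^{-\mathrm{dist}(x,x_0)}$, where $x_0$ is the centre of $B$, and let $\chi=\sqrt{1-\theta}$. Then $|\nabla\chi|\leq\theta$ and $\int_\Lambda\theta\leq C$. We remove each particle with probability $\theta$, by the usual localization in Fock space (see \cite{Lew}):
$$
\Psi_Z(X)=\prod_{x\in X}\chi(x)\prod_{z\in Z}\sqrt{\theta(z)}\ \Psi(X\cup Z)\,.
$$
Integrating over $X$ and $Z$ amounts to summing over all the splittings of one configuration. Hence
\begin{gather*}
\int dZ\,\|\Psi_Z\|^2=\|\Psi\|^2\,,\qquad\int dZ\,\la\Psi_Z,\N\Psi_Z\ra=\int(1-\theta)\|a_x\Psi\|^2dx\,,\\
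\int dZ\,H(\Psi_Z)\leq\iint\Big(|\nabla_x(\chi\psi)|^2+\frac{\chi^2}2\sum_jV_\eps(x-x_j)|\psi|^2\Big)dxdX\,.
\end{gather*}
Now $|\nabla(\chi\psi)|^2\leq(1-\frac\theta2)|\nabla\psi|^2+3\theta|\psi|^2$, and $K(\Psi_Z)\geq0$ for almost every $Z$. Therefore
$$
\frac12\int\theta e_\Psi\leq K(\Psi)+4\int\theta\,\|a_x\Psi\|^2dx\,.
$$
For a unit cube $Q$, \eqref{eq.super} gives $\|\N_Q\Psi\|^2\leq C\int_Qe_\Psi+\|\Psi\|^2$, and so $\la\Psi,\N_Q\Psi\ra\leq\delta\int_Qe_\Psi+C_\delta\|\Psi\|^2$ for all $\delta>0$. We integrate this over the position of $Q$ with the weight $\theta$. For small $\delta$ we obtain $\int\theta e_\Psi\leq C\|\Psi\|_K^2$, and \eqref{eq.loc1} follows.

Two points at distance at most $s$ lie in $z+[0,2s]^3$ for a set of $z$ of measure at least $s^3$. Integrating \eqref{eq.super} over $z$ gives \eqref{eq.loc2} for $\alpha=0$. The other cases follow by a dyadic decomposition of $[\eps,s]$.
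\fin

\subsection{Wigner measures}
Fix a smooth even probability density $k$ supported in the unit ball, and put $k_{\delta,x}(y)=\delta^{-3}k((y-x)/\delta)$. By \eqref{eq.loc1},
\begin{equation}\label{eq.moll}
\int_B\|a_x\Psi-a(k_{\delta,x})\Psi\|^2dx\leq C\delta^2\|\Psi\|_K^2\,,\qquad0<\delta\leq1\,.
\end{equation}

\begin{prop}\label{pr.wigner}
Let $\Phi$ and $\Psi$ be admissible. After an extraction, there is a complex Borel measure $\mu_{\Phi,\Psi}$ on $L^2_{loc}(\rz^3)$ such that $\la\Phi,W(\xi)\Psi\ra\to\int w_\xi\,d\mu_{\Phi,\Psi}$ for all $\xi\in C_c^\infty$. The measures $\mu_\Psi=\mu_{\Psi,\Psi}$ are non-negative, and the following properties hold.
\begin{itemize}
\item[\bf i)] $|\mu_{\Phi,\Psi}|(A)^2\leq\mu_\Phi(A)\mu_\Psi(A)$ for all Borel sets $A$. In particular, the total variation of $\mu_\Phi-\mu_\Psi$ is at most $\limsup(\|\Phi\|+\|\Psi\|)\|\Phi-\Psi\|$.
\item[\bf ii)] Let $P$ be a normally ordered monomial of degree at most $3$ in operators $a^\sharp(\xi_i)$, and $p$ its symbol, obtained by replacing $a(\xi_i)$ with $\la\xi_i,u\ra$. Then $\la\Phi,P\Psi\ra\to\int p\,d\mu_{\Phi,\Psi}$.
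\item[\bf iii)] $\int\big(\|u\|^2_{H^1(B)}+\|u\|^4_{L^4(B)}\big)d\mu_\Psi\leq C\limsup\|\Psi\|_K^2$.
\item[\bf iv)] For $\phi\in C_c^\infty(\rz^3)$ and $Y\in C_c^\infty(\rz^3;\rz^3)$,
$$
\int\phi\,\|a_x\Psi\|^2dx\to\iint\phi|u|^2dx\,d\mu_\Psi\,,\qquad
\int Y\cdot\la a_x\Psi,\nabla a_x\Psi\ra\,dx\to\iint\bar u\,Y\cdot\nabla u\,dx\,d\mu_\Psi\,.
$$
\end{itemize}
\end{prop}
\proof
States on a Fock space with uniformly bounded $\Tr[\varrho_\eps\N]$ have, along a subsequence, a Wigner measure which is a Borel probability measure on the one-particle space \cite[Theorem 6.2]{AN1}. By \eqref{eq.loc1}, this applies to the restriction of the state to the Fock space over $L^2(B)$, for each $B$. A diagonal extraction gives consistent measures, hence a measure $\mu_\Psi$ on $L^2_{loc}$. The measure $\mu_{\Phi,\Psi}$ is obtained by polarization, and i) is the Cauchy--Schwarz inequality for the non-negative form $(\Phi,\Psi)\mapsto\mu_{\Phi,\Psi}(A)$, summed over partitions of $A$.

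By \eqref{eq.loc1}, the functions $z\mapsto\la\Phi,W(\sum z_i\xi_i)\Psi\ra$ are locally bounded in $C^4$: two field operators can be put on each side. So their derivatives of order at most $3$ converge. Reordering costs $O(\eps)$, and ii) follows.

For iii), take an orthonormal basis $(\xi_i)$ of $L^2(B)$ in $C_c^\infty(B)$. Applying ii) and Bessel's inequality to $a(\xi_i)$ and $a(\partial_j\xi_i)$ gives the $H^1$ bound. Fatou's lemma, applied to the distributions of the field operators of $\xi$ and $i\xi$, gives $\int|\la\xi,u\ra|^4d\mu_\Psi\leq C\liminf\|a(\xi)^2\Psi\|^2$. By Jensen's inequality and \eqref{eq.loc2},
$$
\int_B\|a(k_{\delta,x})^2\Psi\|^2dx\leq C\delta^{-3}\iint_{y\in B',\ |y-z|\leq2\delta}\|a_ya_z\Psi\|^2dydz\leq C\|\Psi\|_K^2
$$
when $\eps\leq\delta\leq1/2$. We let $\eps\to0$ and then $\delta\to0$.

The first limit in iv) follows from \eqref{eq.moll}, ii) and iii). For the second one, replace the left factor by $a(k_{\delta,x})\Psi$, at a cost $O(\delta)$. Integrate by parts and replace the right factor by $a(k_{\delta',x})\Psi$, at a cost $C_\delta\delta'$. Then let $\eps$, $\delta'$ and $\delta$ tend to $0$, in this order.
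\fin

We shall also use that, for an admissible $\Psi$, the functions $\xi\mapsto\la\Psi,W(\xi)\Psi\ra$ are equicontinuous on bounded subsets of $L^2(B)$. This follows from \eqref{eq.loc1} and \cite[Lemma 3.1]{AN1}.

\section{Dressed fields}\label{se.dress}
The operator $a^*(\xi)$ does not preserve $\cQ$ when there is a hard core. We correct it with a Jastrow factor, as is done for trial states in \cite{Dys,BBCOS}. The way we use this factor is close to the method of oscillating test functions in perforated domains \cite{CM}.

\subsection{The correlation factor}
The minimizer $\omega^0$ in \eqref{eq.scat} is even, satisfies $0\leq\omega^0\leq1$, and is harmonic for $|x|>R_0$. Hence $\omega^0\leq R_0/|x|$, and $|\nabla\omega^0|\leq C|x|^{-2}$ for $|x|\geq2R_0$. Fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ for $|x|\leq1/2$ and to $0$ for $|x|\geq1$. Testing the Euler--Lagrange equation with $(1-\omega^0)\chi(\cdot/R)$, $R\to\infty$, shows that the outward flux of $2\nabla\omega^0$ through large spheres is $-8\pi\mathfrak a=-1$. We set
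$$
\ell=\eps^{1/4}\,,\qquad\omega(x)=\chi(x/\ell)\,\omega^0(x/\eps)\,,\qquad f=1-\omega\,,\qquad U=2\Delta\omega\cdot1_{\{|x|\geq\ell/2\}}\,.
$$
The functions $\omega$ and $U$ vanish for $|x|>\ell$, and
\begin{gather}
\omega\leq\frac{C\eps}{|x|+\eps}\,,\qquad|\nabla f|\leq\frac{C\eps}{|x|^2}\ \text{ for }|x|\geq2R_0\eps\,,\qquad\int|\nabla f|^2+V_\eps f^2\leq C\eps\,,\label{eq.f1}\\
|U|\leq C\eps\ell^{-3}\,,\qquad\int U=\eps\,,\qquad\int2\nabla f\cdot\nabla\varphi+V_\eps f\varphi=\int U\varphi\,.\label{eq.f2}
\end{gather}
The last identity holds for all $\varphi\in H^1$ with $\int V_\eps|\varphi|^2<\infty$. These bounds imply
\begin{equation}\label{eq.conv}
\int\Big(|\nabla f(x-y)||\nabla f(x-z)|+|U(x-y)|\,\omega(x-z)\Big)dx\leq C\eps^2\,\frac{1_{\{|y-z|\leq2\ell\}}}{|y-z|+\eps}\,.
\end{equation}
For the first term, one uses the $L^2$ bound on $\nabla f$ within distance $2R_0\eps$ of $y$ and $z$, and the pointwise bound elsewhere.

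Given $x$ and $X$, we write $f_j=f(x-x_j)$, and similarly $\omega_j$, $U_j$ and $V_j=V_\eps(x-x_j)$. Gradients without an index are taken in $x$. We define
\begin{gather*}
F=\prod_jf_j\,,\qquad F_j=\prod_{k\neq j}f_k\,,\qquad\Omega=\sum_j\omega_j\,,\qquad D=\sum_jU_j\,,\qquad\rho=\sum_j|U_j|\,,\\
S=\sum_{j\neq k}\nabla f_j\cdot\nabla f_k\prod_{m\neq j,k}f_m\,.
\end{gather*}
Note that $1-F\leq\Omega$, $F\leq e^{-\Omega}$ and $\int_B\Omega\,dx\leq C\ell^2\N_{B'}$. By \eqref{eq.loc1}, \eqref{eq.loc2} and $\eps\ell^{-3}\leq1$,
\begin{equation}\label{eq.rho}
\int dX\int_B\rho\,|\psi(x,X)|^2dx+\int dX\int_B\rho^2|\Psi(X)|^2dx\leq C\|\Psi\|_K^2\,.
\end{equation}

The three-body term $S$ is controlled by the kinetic energy of one particle, wherever the other particles are. This is a many-centre Hardy inequality, proved by the vector field method (compare \cite{HHLT}).

\begin{lem}\label{le.hardy}
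For every configuration $X$ and every $\varphi\in H^1(\Lambda)\cap L^\infty(\Lambda)$,
$$
\int_B|S||\varphi|^2\leq C\int_{B'}|\nabla\varphi|^2+(1+\rho)|\varphi|^2\,.
$$
\end{lem}
\proof
Let $A^2=\sum_j|\nabla f_j|^2$, $\Theta=\sum_j(1-f_j^2)\leq2\Omega$ and $G=e^{-\Theta/4}$. We first show that
\begin{equation}\label{eq.Spt}
|S|\leq CG\,\big(A^2+|\nabla\Theta|^2\big)\,.
\end{equation}
At a given point $x$, let $J=\{j:\omega_j>1/2\}$, $Z=\sum_{j\notin J}\nabla f_j/f_j$ and $Z'=\sum_{j\in J}|\nabla f_j|$. The terms of $S$ with $j,k\notin J$ add up to $F(|Z|^2-\sum_{j\notin J}|\nabla f_j|^2/f_j^2)$. Those with exactly one index in $J$ add up to $2\sum_{j\in J}F_j\nabla f_j\cdot Z$. The remaining ones are bounded by $e^{2-\Omega}Z'^2$. Thus $|S|\leq Ce^{-\Omega}(|Z|^2+A^2+Z'^2)$. Since $\nabla\Theta=-2\sum_jf_j\nabla f_j$,
$$
Z'+\big|Z+\tfrac12\nabla\Theta\big|\leq C\sum_j\omega_j|\nabla f_j|\leq C\,\Omega^{1/2}A\,.
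$$
This gives \eqref{eq.Spt}, because $(1+\Omega)e^{-\Omega}\leq CG$.

Now apply \eqref{eq.f2}, centred at $x_j$, to $f_jG|\varphi|^2$. Drop the non-negative potential term and sum over $j$. We get
$$
\int G\Big(2A^2+\frac14|\nabla\Theta|^2\Big)|\varphi|^2\leq2\int G|\nabla\Theta||\varphi||\nabla\varphi|+\int\rho|\varphi|^2\,.
$$
By Young's inequality and \eqref{eq.Spt}, $\int|S||\varphi|^2\leq C\int|\nabla\varphi|^2+\rho|\varphi|^2$. It remains to replace $\varphi$ by its product with a cutoff function.
\fin

\subsection{Commutation relations}
For $\xi\in C_c^\infty$, the dressed annihilation operator and its adjoint are
$$
(b(\xi)\Psi)(X)=\int\bar\xi(x)F(x,X)\Psi(X\cup x)\,dx\,,\qquad(b^*(\xi)\Psi)(X)=\eps\sum_j\xi(x_j)F(x_j,X^j)\Psi(X^j)\,.
$$
Since $0\leq f\leq1$ and $\int|\nabla f|^2+V_\eps f^2<\infty$, both operators map each sector of $\cQ$ boundedly into $\cQ$. We define
\begin{align*}
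C_\xi(\Phi,\Psi)&=\eps^{-1}\big[K(b^*(\xi)\Phi,\Psi)-K(\Phi,b(\xi)\Psi)\big]\,,\\
T_\xi(\Phi,\Psi)&=\iint\bar\xi(x)\,D(x,X)\,\overline{\Phi(X)}\,\psi(x,X)\,dxdX\,.
\end{align*}
Thus $C_\xi$ is the form of $\eps^{-1}[b(\xi),K_\eps]$.

\begin{prop}\label{pr.comm}
Let $\xi,\zeta\in C_c^\infty$, and let $\Phi,\Psi\in\cQ$ have finitely many non-zero sectors. Then
\begin{itemize}
\item[\bf i)] $\|(b^\sharp(\xi)-a^\sharp(\xi))\Psi\|\leq C\ell\|\Psi\|_K$\,;
\item[\bf ii)] $[b(\xi),b(\zeta)]=0$ and $\big|\la\Phi,([b(\xi),b^*(\zeta)]-\eps\la\xi,\zeta\ra)\Psi\ra\big|\leq C\eps\ell\|\Phi\|_K\|\Psi\|_K$\,;
\item[\bf iii)] $\big|C_\xi(\Phi,\Psi)-\la\Phi,a(-\Delta\xi-\xi)\Psi\ra-T_\xi(\Phi,\Psi)\big|\leq C\ell\|\Phi\|_K\|\Psi\|_K$\,.
\end{itemize}
\end{prop}
\proof
Let $B$ contain the supports of $\xi$ and $\zeta$.

\textbf{i)} We have $|(a(\xi)-b(\xi))\Psi|^2(X)\leq C\ell^2\,\N_{B'}(X)\int_B|\psi(x,X)|^2dx$. Hence both $a(\xi)-b(\xi)$ and its adjoint are bounded by $C\ell(\N_{B'}+\eps)$, and \eqref{eq.loc1} applies.

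\textbf{ii)} The kernel $F(x,X)F(y,X)f(x-y)$ of $b(\xi)b(\zeta)$ is symmetric in $x$ and $y$, so these operators commute. A direct computation gives
\begin{multline*}
\la\Phi,[b(\xi),b^*(\zeta)]\Psi\ra=\eps\iint\bar\xi\zeta F^2\,\overline\Phi\Psi\,dxdX\\
+\iiint\bar\xi(x)\zeta(y)\big(f(x-y)^2-1\big)F(x,X)F(y,X)\overline{\Phi(X\cup y)}\Psi(X\cup x)\,dxdydX\,.
\end{multline*}
In the first term we use $\int_B(1-F^2)\,dx\leq C\ell^2\N_{B'}$. In the second one we use Schur's test with $\int(1-f^2)\leq C\eps\ell^2$.

\textbf{iii)} The term $-\N$ in $K_\eps$ contributes $-\la\Phi,b(\xi)\Psi\ra$, which is handled by i). Bounded functions are dense in each sector of $\cQ$, by truncation. So we may assume that $\Phi$ and $\Psi$ are bounded, and then all the test functions used below in \eqref{eq.f2} are legitimate.

In $H(b^*(\xi)\Phi,\Psi)-H(\Phi,b(\xi)\Psi)$, the interactions inside $X$ cancel. So do the terms in which no derivative $\nabla_{x_j}$ falls on $F$. What remains is $\eps(I_1+I_2)$, with
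\begin{align*}
I_1&=\iint\overline\Phi\Big(\nabla(\bar\xi F)\cdot\nabla\psi+\frac12\sum_jV_j\,\bar\xi F\psi\Big)dxdX\,,\\
I_2&=\sum_j\iint\bar\xi\Big(\nabla_{x_j}F\cdot\big(\nabla_{x_j}(\overline\Phi\psi)-2\psi\nabla_{x_j}\overline\Phi\big)+\frac12V_jF\,\overline\Phi\psi\Big)dxdX\,.
\end{align*}
In $I_1$ we write
$$
\bar\xi\,\nabla F\cdot\nabla\psi=\sum_j\nabla f_j\cdot\nabla(\bar\xi F_j\psi)-\psi\,\nabla F\cdot\nabla\bar\xi-\bar\xi S\psi\,.
$$
We use \eqref{eq.f2} in the variable $x$ for the first term, and we integrate the second one by parts after writing $\nabla F=\nabla(F-1)$. In $I_2$ we use \eqref{eq.f2} in the variable $x_j$, on which $F_j$ does not depend. Each of $I_1$ and $I_2$ produces $\frac12\sum_jU_jF_j$, and we find
$$
I_1+I_2=\la\Phi,a(-\Delta\xi)\Psi\ra+T_\xi(\Phi,\Psi)-R_1-R_2-R_3-2R_4\,,
$$
where
\begin{align*}
R_1&=\iint\overline\Phi\,(1-F)\big(2\nabla\bar\xi\cdot\nabla\psi+\psi\Delta\bar\xi\big)\,,&
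R_2&=\iint\bar\xi\,\overline\Phi\psi\sum_jU_j(1-F_j)\,,\\
R_3&=\iint\bar\xi\,\overline\Phi\,S\psi\,,&
R_4&=\sum_j\iint\bar\xi\,\psi\,\nabla_{x_j}F\cdot\nabla_{x_j}\overline\Phi\,.
\end{align*}
Normalize $\|\Phi\|_K=\|\Psi\|_K=1$. In the following, $x$ is integrated over $B$. By \eqref{eq.loc1}, $|R_1|^2\leq C\iint\Omega|\Phi|^2\leq C\ell^2$. The Cauchy--Schwarz inequality gives
$$
|R_2|^2\leq C\iint\rho|\psi|^2\ \iint\sum_{j\neq k}|U_j|\omega_k|\Phi|^2\,,\qquad
|R_3|^2\leq C\iint|S||\psi|^2\ \iint\sum_{j\neq k}|\nabla f_j||\nabla f_k||\Phi|^2\,.
$$
The first factors are bounded, by \eqref{eq.rho}, Lemma~\ref{le.hardy} and \eqref{eq.loc1}. The second factors are $O(\ell^2)$, by \eqref{eq.conv} and \eqref{eq.loc2} with $\alpha=1$. Finally, by \eqref{eq.f1}, $\int(|x|+\eps)^2|\nabla f|^2\leq C\eps^2\ell$. Hence
$$
|R_4|^2\leq C\iint\sum_j\frac{\eps\,1_{\{|x-x_j|\leq\ell\}}}{(|x-x_j|+\eps)^2}|\psi|^2\ \cdot\ \eps\ell\int dX\sum_{x_j\in B'}|\nabla_{x_j}\Phi|^2\leq C\ell^2\,,
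$$
where we used \eqref{eq.loc2} with $\alpha=2$ and \eqref{eq.loc1}.
\fin

\begin{lem}\label{le.cubic}
We have $|T_\xi(\Phi,\Psi)|\leq C\|\Phi\|_K\|\Psi\|_K$. If $\Phi$ and $\Psi$ are admissible and their Wigner measures exist, then
$$
T_\xi(\Phi,\Psi)\to\int\la\xi,|u|^2u\ra\,d\mu_{\Phi,\Psi}(u)\,.
$$
\end{lem}
\proof
The bound follows from \eqref{eq.rho}. By \eqref{eq.rho} and \eqref{eq.moll}, replacing $\psi(x,\cdot)$ by $a(k_{\delta,x})\Psi$ changes $T_\xi$ by $O(\delta)$. The resulting expression is
$$
\iint\bar\xi(x)\,\eps^{-1}U(x-y)\,\la a_y\Phi,a(k_{\delta,x})a_y\Psi\ra\,dxdy\,.
$$
The map $x\mapsto\xi(x)k_{\delta,x}\in L^2$ is Lipschitz. By \eqref{eq.f2} and the bound on $\|\N_B\Psi\|$, this expression equals
$$
\int\bar\xi(y)\,\la a_y\Phi,a(k_{\delta,y})a_y\Psi\ra\,dy
$$
up to $C_\delta\ell$. Next we replace $a_y\Phi$ by $a(k_{\delta',y})\Phi$. Then we move $a(k_{\delta,y})$ to the left and replace $a_y\Psi$ by $a(k_{\delta',y})\Psi$. Each replacement costs $C_\delta\delta'$, by \eqref{eq.moll} and \eqref{eq.loc1}. By Proposition~\ref{pr.wigner} ii), what is left converges to $\int\la\xi,|u_{\delta'}|^2u_\delta\ra\,d\mu_{\Phi,\Psi}$, where $u_\delta(y)=\la k_{\delta,y},u\ra$. We let $\delta'\to0$ and then $\delta\to0$. Dominated convergence applies by Proposition~\ref{pr.wigner} i) and iii).
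\fin

\subsection{Dressed Weyl operators}
A cutoff at a very large particle number removes all domain questions. By \eqref{eq.loc1}, $\|\N\Psi\|\leq C_L\|\Psi\|_K$. So we can choose $n_\eps$ such that
$$
\|(\N+1)^{1/2}1_{\{n\geq n_\eps\}}\Psi\|\leq\eps\|\Psi\|_K\qquad\text{for all }\Psi\in\cQ\,.
$$
The projection $\Pi=1_{\{n\leq n_\eps\}}$ commutes with $K_\eps$. \emph{From now on $b(\xi)$ stands for $b(\xi)\Pi$, and $b^*(\xi)$ for $\Pi b^*(\xi)$.} These operators are bounded on $\cH$ and on $\cQ$.

Parts i) and ii) of Proposition~\ref{pr.comm} now hold on all of $\cQ$, because the cutoff only affects the sectors $n\geq n_\eps$. In the form $C_\xi$, the cutoff replaces $\Psi$ by $\Pi\Psi$, which has the same Wigner measures. Therefore Proposition~\ref{pr.comm} iii) and Lemma~\ref{le.cubic} give
\begin{equation}\label{eq.Heis}
|C_\xi(\Phi,\Psi)|\leq C\|\Phi\|_K\|\Psi\|_K\,,\qquad C_\xi(\Phi,\Psi)\to\int\la\xi,\cN(u)\ra\,d\mu_{\Phi,\Psi}(u)\,.
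\end{equation}
We set $\beta(\xi)=b(\xi)+b^*(\xi)$ and $\tW(\xi)=e^{i\beta(\xi)}$.

\begin{prop}\label{pr.weyl}
Let $\xi\in C_c^\infty$. For the limits below, $\Phi$ and $\Psi$ are admissible and their Wigner measures exist.
\begin{itemize}
\item[\bf i)] $\|\tW(s\xi)\Psi\|_K\leq e^{C\eps|s|}\|\Psi\|_K$ for all $s\in\rz$, and $\|(\tW(\xi)-W(\xi))\Psi\|\leq C\ell\|\Psi\|_K$.
\item[\bf ii)] The quantity $\eps^{-1}\big[K(\tW(\xi)^*\Phi,\Psi)-K(\Phi,\tW(\xi)\Psi)\big]$ is bounded by $C\|\Phi\|_K\|\Psi\|_K$, and it converges to $-2\int w_\xi(u)\,\im\la\xi,\cN(u)\ra\,d\mu_{\Phi,\Psi}(u)$.
\item[\bf iii)] The sequence $\Psi'=\exp\big(\eps^{-1}(b^*(\xi)-b(\xi))\big)\Psi$ is admissible. Its Wigner measure is the image of $\mu_\Psi$ under $u\mapsto u+\xi$, and
$$
K(\Psi')-K(\Psi)\to\int\Big(\int_0^12\re\la\xi,\cN(u+s\xi)\ra\,ds\Big)d\mu_\Psi(u)\,.
$$
\end{itemize}
\end{prop}
\proof
Write $\beta=\beta(\xi)$ and
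$$
M(\Phi,\Psi):=\eps^{-1}[K(\beta\Phi,\Psi)-K(\Phi,\beta\Psi)]=C_\xi(\Phi,\Psi)-\overline{C_\xi(\Psi,\Phi)}\,.
$$

\textbf{i)} The derivative of $K(e^{is\beta}\Psi)$ is $-i\eps M(e^{is\beta}\Psi,e^{is\beta}\Psi)$, so the first bound follows from \eqref{eq.Heis} and Gronwall's lemma. The second one follows from Proposition~\ref{pr.comm} i) and
$$
(\tW(\xi)-W(\xi))\Psi=i\int_0^1W((1-s)\xi)\big(\beta-a(\xi)-a^*(\xi)\big)e^{is\beta}\Psi\,ds\,.
$$

\textbf{ii)} The quantity equals $i\int_0^1M(e^{-is\beta}\Phi,e^{i(1-s)\beta}\Psi)\,ds$. By i) and $W(\xi)W(\zeta)=W(\xi+\zeta)+O(\eps)$, the two arguments are admissible, and their joint Wigner measure is $w_\xi\,\mu_{\Phi,\Psi}$. We conclude by \eqref{eq.Heis} and dominated convergence.

\textbf{iii)} The vectors $\Psi_s=\exp(s\eps^{-1}(b^*(\xi)-b(\xi)))\Psi=\tW(-is\xi/\eps)\Psi$ are admissible uniformly in $s\in[0,1]$, by i). For $\zeta\in C_c^\infty$, Proposition~\ref{pr.comm} ii) gives
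\begin{align*}
\frac d{ds}\la\Psi_s,\tW(\zeta)\Psi_s\ra&=\frac i\eps\int_0^1\big\la\tW(-\sigma\zeta)\Psi_s,[\beta(\zeta),b^*(\xi)-b(\xi)]\,\tW((1-\sigma)\zeta)\Psi_s\big\ra\,d\sigma\\
&=2i\re\la\zeta,\xi\ra\,\la\Psi_s,\tW(\zeta)\Psi_s\ra+O(\ell)\,.
\end{align*}
So the Wigner measure of $\Psi_s$ is the translate of $\mu_\Psi$ by $s\xi$. Finally $\frac d{ds}K(\Psi_s)=2\re C_\xi(\Psi_s,\Psi_s)$, and \eqref{eq.Heis} applies.
\fin

For a trigonometric polynomial $p=\sum_jc_jw_{\xi_j}$ we put $\tilde p=\sum_jc_j\tW(\xi_j)$. Let $\Psi$ be admissible, with Wigner measure $\mu$. By Proposition~\ref{pr.weyl} i) and ii), $\tilde p\Psi$ is admissible, and
\begin{equation}\label{eq.cond}
\mu_{\tilde p\Psi}=|p|^2\mu\,,\qquad K(\tilde p\Psi)=K(\tilde p^*\tilde p\Psi,\Psi)+O(\eps)\,.
\end{equation}
This allows us to condition a state on the value of the classical field. Trigonometric polynomials are dense in $L^2(\nu)$ for every finite Borel measure $\nu$ on $L^2_{loc}$, since such measures are determined by their characteristic functions.

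\section{Limit of the excitation energy}\label{se.energy}
For a real vector field $Y\in C_c^\infty$ and $\xi\in C_c^\infty$, we set
$$
g_Y(u)=|(\nabla-iY)u|^2+\frac12(|u|^2-1)^2\,,\qquad g=g_0\,,\qquad
\cG_{\xi,Y}(u)=\int_{\rz^3}g(u)-g_Y(u+\xi)\,.
$$
The last integrand has compact support, so $\cG_{\xi,Y}$ is defined on all of $H^1_{loc}$. It is the energy gained by a local modification of $u$, when a magnetic field may be switched on.

\subsection{Almost minimizers}
\begin{lem}\label{le.almost}
If $\Psi$ is admissible with Wigner measure $\mu$, then $\liminf K(\Psi)\geq\int\cG_{\xi,Y}\,d\mu$ for all $\xi$ and $Y$.
\end{lem}
\proof
Let $\Psi'$ be as in Proposition~\ref{pr.weyl} iii). Then $K(\Psi')-K(\Psi)\to\iint(g(u+\xi)-g(u))\,dx\,d\mu$. The diamagnetic inequality $|(\nabla-iY)\psi'|\geq|\nabla|\psi'||$ gives
$$
K(\Psi')-2\int Y\cdot\im\la a_x\Psi',\nabla a_x\Psi'\ra\,dx+\int|Y|^2\|a_x\Psi'\|^2dx\geq K(|\Psi'|)\geq0\,.
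$$
By Proposition~\ref{pr.wigner} iv), the sum of the two terms containing $Y$ converges to $\iint(g_Y(u+\xi)-g(u+\xi))\,dx\,d\mu$. Adding the two limits proves the lemma.
\fin

The magnetic field is essential in the next lemma. Without it, a uniform flow or a straight vortex line could not be ruled out by local modifications. The proof combines the averaged projection of \cite{HKL} with the hole-filling technique of \cite{Wid}. We write $B_R$ for the ball of radius $R$ centred at the origin.

\begin{lem}\label{le.hole}
Let $u\in H^1_{loc}(\rz^3)$ be such that $m(R)=\int_{B_R}g(u)$ grows at most polynomially. Then $\cG(u)\leq\kappa:=\sup_{\xi,Y}\cG_{\xi,Y}(u)$.
\end{lem}
\proof
Assume $\kappa<\infty$. By density, $\xi$ may be any compactly supported $H^1$ function. Let $v-u$ be such a function, supported in $B_{R+2}$. We have
$$
|(\nabla-iY)v|^2=|\nabla|v||^2+\big||v|Y-J\big|^2\,,
$$
where $J=\im(\bar v\nabla v)/|v|$ on $\{v\neq0\}$ and $J=0$ elsewhere. The fields $|v|Y$, $Y\in C_c^\infty(B_{R+2})$, are dense in $L^2(B_{R+2}\cap\{v\neq0\})$. Optimizing over $Y$ therefore gives
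\begin{equation}\label{eq.mod}
m(R+2)\leq\kappa+\int_{B_{R+2}}g(|v|)\,.
\end{equation}

Let $\chi_1$ be smooth, with values in $[0,1]$, equal to $0$ on $B_R$ and to $1$ outside $B_{R+1}$, with $|\nabla\chi_1|\leq2$. Let $\chi_2\in C_c^\infty(B_{R+2})$ be equal to $1$ on $B_{R+1}$. Let $h:[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For $z\in\cz$ we put $u_z=u-z\chi_2$ and
$$
v=\chi_1u_z+(1-\chi_1)\,h(|u_z|)\frac{u_z}{|u_z|}\,,\qquad\text{so that}\qquad|v|=\chi_1|u_z|+(1-\chi_1)h(|u_z|)\,.
$$
This $v$ is allowed in \eqref{eq.mod}. By Fubini's theorem,
$$
\int_\cz\big\|1-h(|u-z|)\big\|^2_{H^1(B_{R+1})}\,dz\leq\big\|1-h(|\cdot|)\big\|_{H^1(\cz)}^2\int_{B_{R+1}}(1+|\nabla u|^2)\,.
$$
A point has zero capacity in the plane, so $h$ can be chosen to make the right-hand side arbitrarily small. Hence there are $h_n$ and $z_n\to0$ such that $h_n(|u-z_n|)\to1$ in $H^1(B_{R+1})$. The modulus is a continuous map on $H^1$. So the corresponding $|v_n|$ converge in $H^1(B_{R+2})$ to
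$$
r=1+\chi_1(|u|-1)\,,
$$
and \eqref{eq.mod} holds with $r$ in place of $|v|$.

We have $g(r)=0$ in $B_R$ and $g(r)\leq g(u)$ outside $B_{R+1}$. In between, $|r^2-1|$ and $||u|-1|$ are both at most $||u|^2-1|$, so $g(r)\leq C_1g(u)$ with an absolute constant $C_1$. Thus
$$
m(R)-\kappa\leq C_1\big(m(R+1)-m(R)\big)\qquad\text{for all }R\geq1\,.
$$
If $m(R)>\kappa$ for some $R$, then $m-\kappa$ grows exponentially, which is excluded.
\fin

\subsection{Lower bound}
\begin{prop}\label{pr.lower}
Assume that $\|\Psi\|$ and $\|K_\eps\Psi\|$ are bounded, and that $\Psi$ has the Wigner measure $\mu$. Then
$$
\int\cG\,d\mu\leq\liminf K(\Psi)\,,\qquad\int\cG^2\,d\mu\leq\limsup\|K_\eps\Psi\|^2\,.
$$
\end{prop}
\proof
Pass to a subsequence along which $K(\Psi)$ tends to its lower limit. After a further extraction, $\la\tilde p\Psi,K_\eps\Psi\ra$ converges for all trigonometric polynomials $p$; here we use that $\xi\mapsto W(\xi)\Psi$ is equicontinuous, again by \cite[Lemma 3.1]{AN1}. By \eqref{eq.cond}, the limit is bounded by $\|p\|_{L^2(\mu)}\limsup\|K_\eps\Psi\|$. So there is $\kappa\in L^2(\mu)$ such that
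$$
\la\tilde p\Psi,K_\eps\Psi\ra\to\int\bar p\,\kappa\,d\mu\,,\qquad\|\kappa\|_{L^2(\mu)}\leq\limsup\|K_\eps\Psi\|\,.
$$
The vector $\tilde p^*\tilde p\Psi$ differs from $\widetilde{|p|^2}\,\Psi$ by $o(1)$ in norm. Hence \eqref{eq.cond} gives $K(\tilde p\Psi)\to\int|p|^2\re\kappa\,d\mu$. Lemma~\ref{le.almost}, applied to $\tilde p\Psi$, now reads
$$
\int|p|^2\big(\re\kappa-\cG_{\xi,Y}\big)\,d\mu\geq0\,.
$$
The function in parentheses is $\mu$-integrable, by Proposition~\ref{pr.wigner} iii). Since $p$ is arbitrary, it is non-negative almost everywhere. A countable dense set of pairs $(\xi,Y)$ suffices to compute the supremum, so $\sup_{\xi,Y}\cG_{\xi,Y}\leq\re\kappa$ almost everywhere.

The bound in Proposition~\ref{pr.wigner} iii) does not depend on the centre of the ball. Therefore $\int(1+|x|)^{-4}g(u)\,dx<\infty$ for $\mu$-almost every $u$. Lemma~\ref{le.hole} yields $0\leq\cG\leq\re\kappa$ almost everywhere. Both claims follow, since $\int\kappa\,d\mu=\lim K(\Psi)$.
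\fin

\noindent{\bf Proof of Theorem~\ref{th.energy} i).}
The existence of $\mu$ is contained in Proposition~\ref{pr.wigner}. Pass to a subsequence along which $K(\Psi)$ tends to its lower limit. For $M\in\nz$ let
\begin{equation}\label{eq.cut}
\Psi^M=1_{[0,M]}(K_\eps)\Psi\,,\qquad\text{so that}\quad K(\Psi^M)\leq K(\Psi)\,,\quad\|\Psi-\Psi^M\|^2\leq C/M\,.
\end{equation}
After a further extraction, each $\Psi^M$ has a Wigner measure $\mu^M$. We have $\int\cG\,d\mu^M\leq\lim K(\Psi)$ by Proposition~\ref{pr.lower}, and $\mu^M\to\mu$ in total variation by Proposition~\ref{pr.wigner} i). We pass to the limit with $\min(\cG,R)$ in place of $\cG$, and then let $R\to\infty$.
\fin

\subsection{Construction of states}\label{se.constr}
\noindent{\bf Proof of Theorem~\ref{th.energy} ii).}
Let $\mathcal R$ be the set of measures for which the conclusion holds. It is convex. Suppose that $\mu_n\in\mathcal R$, that the characteristic functions of $\mu_n$ converge to that of $\mu$, and that $\int\cG\,d\mu_n\to\int\cG\,d\mu<\infty$. Then $\mu\in\mathcal R$, by a diagonal choice over a countable dense set of $\xi$ and equicontinuity. By the law of large numbers, it is therefore enough to show that $\delta_u\in\mathcal R$ for all $u\in\cE$.

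Let $\Psi_0$ be a normalized ground state of $K_\eps$ which is an eigenvector of $\N$. By part i), any Wigner measure of a subsequence is carried by $\{\cG=0\}$, the circle of constants of modulus one. It is also invariant under $u\mapsto e^{i\theta}u$. So the whole sequence has as Wigner measure the uniform measure $\nu$ on this circle.

Let $\int|p|^2d\nu=1$. By \eqref{eq.cond}, $\tilde p\Psi_0$ has the Wigner measure $|p|^2\nu$, its norm tends to $1$, and its energy is $O(\eps)$. Proposition~\ref{pr.weyl} iii) then shows that the translate of $|p|^2\nu$ by any $\xi\in C_c^\infty$ belongs to $\mathcal R$. Letting $|p|^2\nu$ concentrate at a point $c$ of the circle, we get $\delta_{c+\xi}\in\mathcal R$.

It remains to approximate $u\in\cE$ in $L^2_{loc}$ by functions $c+\xi$, with convergence of the energy. Since $\nabla u\in L^2$, we have $u=c+v$ with $v\in L^6$, and $|c|=1$ because $|u|^2-1\in L^2$. The energy is continuous under $H^1$ perturbations of $u$, and mollification is such a perturbation. So we may assume that $v$ is smooth and tends to $0$ at infinity. For large $|x|$ we can then write $u=ce^h$, with $h\in L^6$, $\nabla h\in L^2$ and $\re h\in L^2$. Replace $h$ by $\chi(\cdot/R)h$, where $\chi$ is the cutoff of Section~\ref{se.dress}. The energy of the new function in $\{|x|>R/2\}$ tends to $0$ as $R\to\infty$, because $\|h\nabla(\chi(\cdot/R))\|_2\leq C\|h\|_{L^6(|x|>R/2)}$.
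\fin

\section{Dynamical dilute limit}\label{se.dyn}
Let $\Psi$ be admissible and $\Psi(t)=e^{-itK_\eps/\eps}\Psi$. The norm $\|\Psi(t)\|_K$ is constant in time. So all the local estimates above hold uniformly in $t$.

\subsection{The Liouville equation}
\begin{prop}\label{pr.liouville}
There is a subsequence along which $\Psi(t)$ has a Wigner measure $\mu_t$ for every $t\in\rz$. If $t_\eps\to t$, then $\Psi(t_\eps)$ also has the Wigner measure $\mu_t$. For all $\xi\in C_c^\infty$,
\begin{equation}\label{eq.liouville}
\int w_\xi\,d\mu_t=\int w_\xi\,d\mu_0+2i\int_0^t\int w_\xi(u)\,\im\la\xi,\cN(u)\ra\,d\mu_s(u)\,ds\,.
\end{equation}
\end{prop}
\proof
The operator $\tW=\tW(\xi)$ is bounded on $\cQ$. Hence $G_\eps(t,\xi)=\la\Psi(t),\tW\Psi(t)\ra$ is $C^1$ in $t$, with
$$
\partial_tG_\eps(t,\xi)=-\frac i\eps\Big[K(\tW^*\Psi(t),\Psi(t))-K(\Psi(t),\tW\Psi(t))\Big]\,.
$$
By Proposition~\ref{pr.weyl}, this derivative is bounded uniformly in $t$ and $\eps$, and $G_\eps(t,\xi)=\la\Psi(t),W(\xi)\Psi(t)\ra+O(\ell)$. A diagonal extraction over rational times, with Proposition~\ref{pr.wigner}, gives the first two claims. We then integrate $\partial_tG_\eps$ and use Proposition~\ref{pr.weyl} ii) with dominated convergence.
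\fin

\subsection{Uniqueness for the classical equation}
\begin{lem}\label{le.unique}
Let $u_0\in\cE$, and let $u:[0,T]\to L^2_{loc}$ be measurable, with $\int_0^T\cG(u(t))^2dt<\infty$. Assume that for almost every $t$
$$
u(t)=u_0-i\int_0^t\cN(u(s))\,ds\qquad\text{in }\mathcal D'(\rz^3)\,.
$$
Then $u(t)=\mathbf F_tu_0$ for almost every $t$.
\end{lem}
\proof
For $u\in\cE$ put $u_>=|u|1_{\{|u|>2\}}$. The Sobolev inequality for $(|u|-1)_+$ gives $\|u_>\|_6\leq C\cG(u)^{1/2}$. Moreover $|(|u|^2-1)u|\leq2||u|^2-1|+u_>^3$. Hence $u_>\in L^4_tL^6_x$ and $(|u|^2-1)u\in L^1_tL^2_x$. The same holds for $v(t)=\mathbf F_tu_0$.

The difference $d=u-v$ belongs to $L^1_t(L^\infty_x+L^6_x)$ and solves
$$
i\partial_td+\Delta d=h:=(|u|^2-1)u-(|v|^2-1)v\,,\qquad d(0)=0\,.
$$
Testing with free evolutions of Schwartz functions gives $d(t)=-i\int_0^te^{i(t-s)\Delta}h(s)\,ds$. By the Strichartz estimates \cite{Caz}, $d\in L^\infty_tL^2_x\cap L^4_tL^3_x$. We have $|h|\leq C(1+u_>^2+v_>^2)|d|$. On an interval $I$ at whose left end $d$ vanishes, we estimate the first part in $L^1_tL^2_x$ and the rest in $L^{4/3}_tL^{3/2}_x$:
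$$
\|d\|_{L^\infty_IL^2\cap L^4_IL^3}\leq C\Big(|I|+\|u_>\|^2_{L^4_IL^6}+\|v_>\|^2_{L^4_IL^6}\Big)\|d\|_{L^\infty_IL^2\cap L^4_IL^3}\,.
$$
Finitely many intervals on which the prefactor is less than $1$ cover $[0,T]$. So $d=0$.
\fin

\subsection{Proof of the main result}
We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which we recall. Let $c=(c_i)$ be a Borel vector field on $\rz^\nz$. Let $(\nu_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures, with $\int_0^T\int|c_i|\,d\nu_tdt<\infty$ for each $i$. Assume that $\partial_t\nu_t+\mathrm{div}(c\nu_t)=0$ in duality with smooth cylindrical functions. Then there is a probability measure on $C([0,T];\rz^\nz)$, with time marginals $\nu_t$, which is carried by the paths whose coordinates are absolutely continuous and solve $\dot y_i=c_i(y)$.

\medskip
\noindent{\bf Proof of Theorem~\ref{th.main}.}
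Theorem~\ref{th.energy} gives $\mu_0(\cE)=1$. We treat $t\in[0,T]$; negative times are similar. Define $\Psi^M$ by \eqref{eq.cut}, with $M$ large. From any subsequence we can extract a further one along which Proposition~\ref{pr.liouville} holds for $\Psi$ and for all the $\Psi^M$. Call the corresponding measures $\mu_t$ and $\mu^M_t$. Since $\|K_\eps\Psi^M(t)\|\leq M$, Proposition~\ref{pr.lower} gives
\begin{equation}\label{eq.second}
\int\cG^2\,d\mu_t^M\leq M^2\qquad\text{for all }t\,.
\end{equation}

Choose a sequence $(\xi_i)$ in $C_c^\infty(\rz^3)$ which is dense in $C_c^\infty(B_R)$ for each $R\in\nz$. The map $\iota(u)=(\re\la\xi_i,u\ra)_i$ is a continuous injection of the Polish space $L^2_{loc}$ into $\rz^\nz$. So it is a Borel isomorphism onto a Borel set. Put $c_i(\iota u)=\im\la\xi_i,\cN(u)\ra$ for $u\in\cE$, and $c_i=0$ outside $\iota(\cE)$.

Let $\nu_t$ be $\iota_*\mu_t^M$ divided by its total mass, which does not depend on $t$. The functions $c_i$ are integrable by Proposition~\ref{pr.wigner} iii). Equation \eqref{eq.liouville} shows that $\nu_t$ is weakly continuous, and that it solves the continuity equation against the characters of $\rz^\nz$. By Fourier inversion and a cutoff, the equation holds against all smooth cylindrical functions with bounded derivatives.

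The superposition principle applies. By \eqref{eq.second} and Fubini's theorem, almost every path $y$ has the following properties: $y(0)=\iota(u_0)$ with $u_0\in\cE$, and $y(t)=\iota(u(t))$ for almost every $t$, with $\int_0^T\cG(u(t))^2dt<\infty$. The equations $\dot y_i=c_i(y)$ say that $u$ satisfies the hypothesis of Lemma~\ref{le.unique}. Hence $y(t)=\iota(\mathbf F_tu_0)$ for almost every $t$, and then for all $t$ by continuity. This proves $\mu^M_t=(\mathbf F_t)_*\mu^M_0$.

By \eqref{eq.cut} and Proposition~\ref{pr.wigner} i), $\mu_t^M\to\mu_t$ in total variation as $M\to\infty$, for every $t$. So $\mu_t=(\mathbf F_t)_*\mu_0$. This limit does not depend on the subsequence, and therefore the whole sequence converges, also along times $t_\eps\to t$.

Finally, the non-negative operators $\phi\gamma_\eps(t_\eps)\phi$ converge weakly to $\int|\phi u\ra\la\phi u|\,d\mu_t$, by Proposition~\ref{pr.wigner} ii). Their traces converge to the trace of the limit, by Proposition~\ref{pr.wigner} iv). As in \cite{AN2}, these two facts imply the convergence in trace norm \cite{DA}.
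\fin

\subsection{A statement uniform in the volume}
The next consequence does not mention Wigner measures. Apart from the energy bound, it only requires information on the initial state in a bounded region.

\begin{cor}\label{co.unif}
Let $u_0\in\cE$ and $u_t=\mathbf F_tu_0$. Let $E,T,\eta>0$ and let $\phi\in C_c^\infty(\rz^3)$ be real. There is $\delta>0$ with the following property. For all $\eps\leq\delta$, \emph{all} $L\geq4/\delta$ and every normal state such that
$$
\Tr[\varrho K_\eps]\leq E\,,\qquad\Tr\,\big|1_{B_{1/\delta}}\big(\gamma(0)-|u_0\ra\la u_0|\big)1_{B_{1/\delta}}\big|\leq\delta\,,
$$
one has
$$
\sup_{|t|\leq T}\Tr\,\big|\phi\big(\gamma(t)-|u_t\ra\la u_t|\big)\phi\big|\leq\eta\,.
$$
\end{cor}
\proof
Otherwise there are counterexamples with $\delta\to0$, at times which converge. After an extraction, they have a Wigner measure $\mu_0$ carried by $\cE$. By Proposition~\ref{pr.wigner} ii), $\int|\la\xi,u\ra|^2d\mu_0=|\la\xi,u_0\ra|^2$ for all $\xi\in C_c^\infty$. Taking $\xi$ orthogonal to $u_0$, we see that $\mu_0$ is carried by $\cz u_0\cap\cE=\{e^{i\theta}u_0:\theta\in\rz\}$. The flow commutes with constant phases, so Theorem~\ref{th.main} gives a contradiction.
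\fin

\section{Examples}\label{se.ex}
We give two applications. As in \cite{AN2}, $\delta_u^{S^1}$ denotes the uniform measure on the circle $\{e^{i\theta}u\}$.

\subsection{Ground states and the removal of an obstacle}
We saw in Section~\ref{se.constr} that ground states of $K_\eps$ with a fixed particle number have the Wigner measure $\delta_1^{S^1}$. Now let $\phi\in C_c^\infty(\rz^3)$ be a real external potential, and put
$$
K_\eps^\phi=K_\eps+\int\phi(x)\,a_x^*a_x\,dx\,.
$$

\begin{prop}
The functional $\cG(u)+\int\phi|u|^2$ has a positive minimizer $u_\phi$ on $\cE$, and the other minimizers are $e^{i\theta}u_\phi$. We have
$$
\lim_{\eps\to0}\ \inf\mathrm{spec}\,K_\eps^\phi=\cG(u_\phi)+\int\phi\,u_\phi^2\,.
$$
Let $\varrho_\eps$ be a ground state of $K_\eps^\phi$ which commutes with $\N$. Then $\varrho_\eps(t)$, evolved with $K_\eps$, has the Wigner measure $\delta^{S^1}_{\mathbf F_tu_\phi}$ for every $t$.
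\end{prop}
\proof
By \eqref{eq.loc1}, the perturbation is bounded by $\frac12K_\eps+C$ in the sense of forms. So the ground states of $K_\eps^\phi$ satisfy \eqref{eq.hyp}. Theorem~\ref{th.energy} and Proposition~\ref{pr.wigner} iv) show that the lowest eigenvalue converges to the infimum of the functional, and that every Wigner measure of these states is carried by minimizers.

We have $\cG(|u|)\leq\cG(u)$, and on non-negative functions the functional is strictly convex in $u^2$. Hence all the minimizers have the same modulus $u_\phi$, which is itself a minimizer. It is positive by the strong maximum principle. The equality $|\nabla u|=|\nabla u_\phi|$ then forces a constant phase. Gauge invariance identifies the Wigner measure as $\delta^{S^1}_{u_\phi}$, and Theorem~\ref{th.main} applies.
\fin

When the obstacle is removed, the exact ground state thus emits the nonlinear sound pulse $\mathbf F_tu_\phi$, whatever the size of the box. The linearization of \eqref{eq.GP} at $u=1$ has Bogoliubov's dispersion relation $\sqrt{|k|^4+2|k|^2}$.

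\subsection{Vortex rings and solitary waves}
For every speed $c\in(0,\sqrt2)$, equation \eqref{eq.GP} has a non-constant travelling wave $u_c(x-cte_1)$ with $u_c\in\cE$ \cite{Mar}. Travelling vortex rings of small speed were constructed in \cite{BOS}. Let $u_c$ be any of these profiles.

By Theorem~\ref{th.energy}, there are many-body states with Wigner measure $\delta_{u_c}$ whose total excitation energy converges to $\cG(u_c)$. By Theorem~\ref{th.main}, \emph{every} sequence of states with bounded excitation energy and with Wigner measure $\delta_{u_c}$ or $\delta^{S^1}_{u_c}$ satisfies
$$
\phi\,\gamma_\eps(t)\,\phi\to\big|\phi\,u_c(\cdot-cte_1)\big\ra\big\la\phi\,u_c(\cdot-cte_1)\big|
$$
in trace norm, for all $t$ and all real $\phi\in C_c^\infty$. In this sense a single vortex ring travels through the dilute hard-sphere gas, in the thermodynamic limit, with the shape and the speed predicted by Gross--Pitaevskii theory.

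\end{document}
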